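# Optimal fractal uncertainty principles for the short-time Fourier transform and the Fourier transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knutsen proved a fractal uncertainty principle (FUP) for the short-time Fourier transform with the Gaussian window. We prove one that holds uniformly over all $L^2$ windows, under an optimal directional porosity condition. The main ingredient is a new FUP for the Fourier transform on $\mathbb R^n$. It holds whenever, for each subspace $W$, either the physical set is porous along $W$ or the frequency set is porous along $W^\perp$. This condition is also optimal, and it removes the line porosity hypothesis from Cohen's theorem.

## 1. Introduction

We write $\mathcal Fu(\xi)=\hat u(\xi)=\int u(x)e^{-2\pi ix\cdot\xi}dx$ and $E(r)=\{x:\operatorname{dist}(x,E)\le r\}$. For $z=(x,\omega)$ and $w=(y,\eta)$ in $\mathbb R^{2d}$, put
$$\pi(z)g(t)=e^{2\pi i\omega\cdot t}g(t-x),\qquad V_gf(z)=\langle f,\pi(z)g\rangle,\qquad \sigma(z,w)=\omega\cdot y-x\cdot\eta .$$
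Moyal's identity says $\|V_gf\|_2=\|f\|_2\|g\|_2$. The localization operator $P^g_\Omega$ is defined by $\langle P_\Omega^gf,f\rangle=\int_\Omega|V_gf|^2$. With $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$, the modulation space norm is $\|f\|_{M^p}=\|V_\varphi f\|_p$, so $M^2=L^2$. See [Gr] for standard time-frequency analysis.

**Definition.** Let $W\subset\mathbb R^n$ be a linear subspace and $0<\nu<1$. A set $E\subset\mathbb R^n$ is *$\nu$-porous along $W$ on scales $a$ to $b$* if for every $x\in\mathbb R^n$ and every $r>0$ with $a\le r\le b$, there is $v\in W$ with
$$|v|\le r,\qquad \operatorname{dist}(x+v,E)\ge\nu r .$$

Porosity along $W$ implies porosity along every larger subspace. No nonempty set is porous along $\{0\}$. Ordinary porosity is porosity along $\mathbb R^n$, and *line porosity* is porosity along every line.

### 1.1 Previous results

**Time-frequency FUP.** Knutsen [Kn] proved the following. If $\Omega\subset\mathbb R^{2d}$ is, up to a null set, $\nu$-porous on scales $h$ to $1$, then
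$$\|V_\varphi f\|_{L^p(\Omega)}\le Ch^{\beta/p}\|f\|_{M^p},\qquad 1\le p<\infty. \tag{1}$$
This can be deduced from the smallness of $\sup_z|\Omega\cap B(z,1)|$. Estimates in terms of local volume are also known for Hermite windows [AS] and for other windows with extra regularity [CN]. For general $L^2$ windows, small local volume gives no power decay; see Theorem D.

**Fourier FUP.** Bourgain and Dyatlov [BD] proved $\|1_X\mathcal F^{-1}1_Y\|\le Ch^\beta$ when $X\subset[-1,1]$ is porous on scales $h$ to $1$ and $Y\subset[-h^{-1},h^{-1}]$ is porous on scales $1$ to $h^{-1}$.

In $\mathbb R^n$, the best general result I know is due to Cohen [C1], building on Han and Schlag [HS]. It requires $X$ to be porous and $Y$ to be line porous. Jin, Zhang and Zhang [JZZ] made it quantitative.

For discrete self-similar Cantor sets, orthogonal subspaces are known to be the only obstruction. This was proved by counting torsion points, by Cohen [C2] for $n=2$ and by Li and Zhang [LZ] for all $n$. Li and Zhang describe a continuous FUP with symmetric hypotheses, in place of line porosity, as a major open problem [LZ, §1.1].

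### 1.2 New results

Let $0<h\le1$, and let $W^\sigma$ denote the orthogonal complement of $W$ with respect to $\sigma$. The subspaces below include $\{0\}$ and the whole space.

* A **pair** $X,Y\subset\mathbb R^n$ is *$(\nu,h)$-admissible* if for every subspace $W$, either $X$ is $\nu$-porous along $W$ on scales $h$ to $1$, or $Y$ is $\nu$-porous along $W^\perp$ on scales $1$ to $h^{-1}$.
* A **set** $\Omega\subset\mathbb R^{2d}$ is *$(\nu,h)$-admissible* if for every subspace $W$, either $\Omega$ is $\nu$-porous along $W$ on scales $h$ to $1$, or $\Omega$ is $\nu$-porous along $W^\sigma$ on scales $1$ to $h^{-1}$.

All sets are measurable, and they may be unbounded. For example, $\Omega$ is admissible if it is $\nu$-porous along every $d$-dimensional subspace on scales $h$ to $h^{-1}$.

**Theorem A (all windows).** *There are $C,\beta>0$, depending only on $d$ and $\nu$, such that every $(\nu,h)$-admissible $\Omega\subset\mathbb R^{2d}$ satisfies*
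$$\int_\Omega|V_gf|^2\le Ch^\beta\|f\|_2^2\|g\|_2^2\qquad\text{for all }f,g\in L^2(\mathbb R^d). \tag{2}$$
*More generally, for $1\le p<\infty$ and $1\le q\le\min(p,p')$,*
$$\|V_gf\|_{L^p(\Omega)}\le Ch^{\beta/p}\|f\|_{M^p}\|g\|_{M^q}. \tag{3}$$
*If $\Omega$ is only $\nu$-porous on scales $h$ to $1$, then (3) holds with $\beta(1/p-1/q')$ in place of $\beta/p$.*

The last sentence contains (1) as the case $g=\varphi$, $q=1$. It is a volume estimate of the kind found in [CN], and it gives no decay at $p=q=2$. The new content is (2) and (3).

**Theorem B (FUP in $\mathbb R^n$).** *There are $C,\beta>0$, depending only on $n$ and $\nu$, such that every $(\nu,h)$-admissible pair $X,Y\subset\mathbb R^n$ satisfies*
$$\|1_X\mathcal F^{-1}1_Y\|_{L^2\to L^2}\le Ch^\beta .$$

In particular, for any $1\le k\le n$, it suffices that $X$ be porous along all $k$-planes and $Y$ along all $(n+1-k)$-planes. Cohen's theorem is the case $k=n$. A symmetric sufficient condition is that both sets be porous along all $\lceil n/2\rceil$-planes. In $\mathbb R^3$, for instance, both sets may contain lines.

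The two theorems are linked by an inequality valid for all sets. Let $\mathcal F_\sigma b(w)=\int e^{2\pi i\sigma(z,w)}b(z)\,dz$ be the symplectic Fourier transform.

**Theorem C (transference).** *For every $\Omega\subset\mathbb R^{2d}$ and every $g$ with $\|g\|_2=1$,*
$$\|P^g_\Omega\|\le\|1_\Omega\mathcal F_\sigma1_\Omega\|.$$

Earlier transference results [De, GJ] concern annihilating pairs and bound the energy outside $\Omega$ from below.

Neither admissibility condition can be weakened by testing fewer subspaces. To make this precise, let $\mathcal A,\mathcal B$ be families of subspaces that are closed in each Grassmannian. Suppose we assume porosity along the members of $\mathcal A$ at small scales and along the members of $\mathcal B$ at large scales. This implies admissibility if, for every $W$, either $W$ contains a member of $\mathcal A$ or its complement ($W^\perp$ or $W^\sigma$) contains a member of $\mathcal B$. In every other case the FUP fails.

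**Theorem D (optimality).** *Suppose $W$ contains no member of $\mathcal A$.*

*(i) Suppose $W^\perp$ contains no member of $\mathcal B$. Then for some $\nu>0$ and all $h$, there are sets with $\|1_{X}\mathcal F^{-1}1_Y\|=1$ such that $X$ is $\nu$-porous along all members of $\mathcal A$ on scales $h$ to $1$, and $Y$ is $\nu$-porous along all members of $\mathcal B$ on scales $1$ to $\infty$.*

*(ii) Suppose $n=2d$ and $W^\sigma$ contains no member of $\mathcal B$. Then there are $\nu,c>0$ and closed sets $\Omega_h$ with both porosity properties in (i), such that $\sup_{\|g\|_2=1}\|P^g_{\Omega_h}\|\ge c$ for all $h$. Moreover, a single $g\in L^2$ satisfies $\limsup_{h\to0}\log(1/h)\,\|P^g_{\Omega_h}\|=\infty$.*

Taking $\mathcal A=\{\mathbb R^{2d}\}$ and $\mathcal B=\emptyset$ shows that Knutsen's hypothesis alone does not suffice for $L^2$ windows.

There is also an exact criterion for individual sets. Call $K$ *porous along $W$* if it is $\nu$-porous along $W$ on scales $0$ to $1$ for some $\nu$.

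**Corollary E (dichotomy).**

*(i) For $K,K'\subset\mathbb R^n$, let*
$$N(h)=\sup_{a\ge1,\ b\ge1/h}\|1_{(aK)(h)}\mathcal F^{-1}1_{(bK')(1)}\|.$$
*If for every $W$ either $K$ is porous along $W$ or $K'$ is porous along $W^\perp$, then $N(h)=O(h^\beta)$ for some $\beta>0$. Otherwise $N\equiv1$.*

*(ii) For $K\subset\mathbb R^2$, let*
$$M(h)=\sup_{b\ge1/h}\ \sup_{\|g\|_2=1}\|P^g_{(bK)(h)}\|.$$
*If $K$ is porous along every line, then $M(h)=O(h^\beta)$ for some $\beta>0$. Otherwise $M\equiv1$.*

The proofs use neither an earlier FUP nor the Beurling–Malliavin theorem. They do use compactness, so they give no explicit value of $\beta$.

## 2. The supports of a distribution and its Fourier transform

In this section $0\ne u\in\mathcal S'(\mathbb R^n)$, $S=\operatorname{supp}u$ and $\Sigma=\operatorname{supp}\hat u$. We find a subspace $W$ such that $S$ nearly contains a small disc parallel to $W$, and $\Sigma$ nearly contains large discs parallel to $W^\perp$.

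The first lemma is a relative of the microlocal Holmgren theorem [Hö, Theorem 8.5.6] and of Beurling's gap theorem. Its proof adapts the Gaussian transform and subharmonicity argument used for Kashiwara's "watermelon" theorem; see [Sj].

**Lemma 1.** *If $y\in\mathbb R^n$ and $p$ is a point of $S$ nearest to $y$, then*
$$\operatorname{dist}(y-p,\ \Sigma/R)\to0\qquad(R\to\infty).$$

*Proof.* For $z\in\mathbb C^n$, let $\psi_{R,z}(x)=\exp\big(-\pi R\sum_j(x_j-z_j)^2\big)$ and $T_R(z)=u(\psi_{R,z})$. Then $T_R$ is entire, and $R^{n/2}T_R|_{\mathbb R^n}\to u$ as distributions when $R\to\infty$.

*Step 1: two bounds.* We claim that as $R\to\infty$, uniformly for $a,b$ in bounded subsets of $\mathbb R^n$,
$$\frac{\log|T_R(a-ib)|}{\pi R}\le|b|^2-\operatorname{dist}(a,S)^2+o(1), \tag{4}$$
$$\frac{\log|T_R(a-ib)|}{\pi R}\le|b|^2-\operatorname{dist}(b,\Sigma/R)^2+o(1). \tag{5}$$

If $v\in\mathcal S'$ has support $E$ and $\varepsilon>0$, then for some $C,N$,
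$$|v(\psi)|\le C\max_{|\alpha|\le N}\ \sup_{x\in E(\varepsilon)}(1+|x|)^N|\partial^\alpha\psi(x)|.$$
To see this, multiply $\psi$ by a cutoff with bounded derivatives that equals $1$ near $E$ and is supported in $E(\varepsilon)$.

Apply this estimate to both sides of $u(\psi)=\hat u(\mathcal F^{-1}\psi)$, using
$$\psi_{R,a-ib}(x)=e^{\pi R|b|^2}e^{-\pi R|x-a|^2}e^{-2\pi iRb\cdot(x-a)},$$
$$\mathcal F^{-1}\psi_{R,a-ib}(\xi)=R^{-n/2}e^{\pi R|b|^2}e^{-\pi R|\xi/R-b|^2}e^{2\pi ia\cdot\xi}.$$
The derivatives and weights cost a power of $R$ times a polynomial in $|x-a|$, respectively $|\xi/R-b|$. The polynomial is absorbed by replacing $R$ with $R-1$ in the decaying Gaussian. The distances in (4) and (5) stay bounded, because $S$ and $\Sigma$ are nonempty. Since $\varepsilon$ is arbitrary, the claim follows.

*Step 2: the maximum principle.* The case $y=p$ is trivial. Otherwise write $y-p=\ell e$ with $\ell>0$ and $|e|=1$. Suppose the lemma fails. Then for some $\eta\in(0,1)$,
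$$\operatorname{dist}(\ell e,\Sigma/R)\ge2\eta$$
along a sequence $R\to\infty$. We restrict to this sequence.

Consider the rectangle and boundary segment
$$D=\{s-it:0\le s\le\ell,\ |t|\le\ell+2\},\qquad I=\{-it:|t-\ell|\le\eta\}.$$
Let $H:D\to[0,1]$ be continuous and harmonic inside, with boundary values that vanish off $I$ and are not identically zero. Then $H>0$ inside $D$. Harnack's inequality, in a disc tangent to the imaginary axis at $0$, gives $H(\delta)\ge c\delta$ for small $\delta>0$, with $c>0$. So we can fix $\delta\in(0,\ell)$, and then $\varepsilon>0$, such that
$$m:=\eta^2H(\delta)-\delta^2-2\ell\varepsilon>0 .$$

For real $a$ with $|a-p|\le\varepsilon$, the function
$$U(\zeta)=\frac{\log|T_R(a+\zeta e)|}{\pi R}+\operatorname{Re}(\zeta^2)$$
is subharmonic or identically $-\infty$. Let $\zeta=s-it$ lie in the shifted rectangle $D-\delta$. By (4),
$$U(\zeta)\le s^2-\operatorname{dist}(a+se,S)^2+o(1).$$
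For $-\delta\le s\le0$, this is at most $\delta^2+o(1)$. For $0\le s\le\ell$, we have $\operatorname{dist}(p+se,S)=s$ because $p$ is nearest to $y$. Hence in this range
$$U(\zeta)\le s^2-(s-\varepsilon)_+^2+o(1)\le2\ell\varepsilon+o(1).$$
On $I-\delta$ we have $\operatorname{dist}(te,\Sigma/R)\ge\eta$, so (5) gives $U\le\delta^2-\eta^2+o(1)$ there.

Together these bounds give
$$U(\zeta)+\eta^2H(\zeta+\delta)\le\delta^2+2\ell\varepsilon+o(1)\qquad\text{on }\partial(D-\delta).$$
By the maximum principle, $U(0)\le-m+o(1)$, uniformly in $a$. Thus $R^{n/2}T_R\to0$ uniformly on $B(p,\varepsilon)$ along our sequence. So $u$ vanishes near $p$, contradicting $p\in S$. ∎

For each $y\in\mathbb R^n$, choose a nearest point $p(y)\in S$. The next fact is a standard consequence of Alexandrov's theorem, which says that a finite convex function has a second-order Taylor expansion at almost every point [EG, §6.4].

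**Lemma 2.** *There are $y_0\in\mathbb R^n$ and a symmetric matrix $Q$ such that*
$$p(y_0+w)=p(y_0)+Qw+o(|w|)\qquad(w\to0).$$

*Proof.* The function
$$\Phi(y)=\max_{p\in S}\big(y\cdot p-\tfrac12|p|^2\big)=\tfrac12\big(|y|^2-\operatorname{dist}(y,S)^2\big)$$
is finite and convex, and it satisfies
$$\Phi(y')\ge\Phi(y)+p(y)\cdot(y'-y). \tag{6}$$
By Alexandrov's theorem, at some $y_0$ we have
$$\Phi(y_0+w)=\Phi(y_0)+p_0\cdot w+\tfrac12w\cdot Qw+o(|w|^2)$$
with $Q$ symmetric. By (6), $p_0=p(y_0)$.

Apply (6) with $y=y_0+w$ and $y'=y+\tau|w|e$, where $|e|=1$ and $0<\tau<1$. Dividing by $\tau|w|$ gives
$$e\cdot\big(p(y_0+w)-p_0-Qw\big)\le\tfrac12\tau\|Q\||w|+\tau^{-1}o(|w|),$$
uniformly in $e$. Take the supremum over $e$, divide by $|w|$, let $w\to0$, and then let $\tau\to0$. ∎

**Proposition 3.** *There is a subspace $W$ such that, for every $\varepsilon>0$, the following hold.*

*(a) There are $x\in\mathbb R^n$ and $r\in(0,1]$ with $\operatorname{dist}(x+v,S)\le\varepsilon r$ for all $v\in W$, $|v|\le r$.*

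*(b) For every sufficiently large $\rho$, there is $\xi\in\mathbb R^n$ with $\operatorname{dist}(\xi+v,\Sigma)\le\varepsilon\rho$ for all $v\in W^\perp$, $|v|\le\rho$.*

*Proof.* Let $W$ be the range of $Q$. Since $Q$ is symmetric, $W^\perp=\ker Q$.

Each $v\in W$ equals $Qw$ for some $w$ with $|w|\le C|v|$. Lemma 2 then gives $\operatorname{dist}(p(y_0)+v,S)=o(|v|)$. This proves (a).

For (b), put $\xi_0=y_0-p(y_0)$. By Lemma 2 there is $r>0$ such that $|p(y_0+v)-p(y_0)|\le\varepsilon r/2$ for all $v\in\ker Q$ with $|v|\le r$. For each such $v$, Lemma 1 at the point $y_0+v$ gives
$$\limsup_{R\to\infty}\operatorname{dist}(\xi_0+v,\Sigma/R)\le\varepsilon r/2 .$$
These distances are $1$-Lipschitz in $v$, and $v$ ranges over a compact set. So for all large $R$ they are at most $\varepsilon r$ for all such $v$ simultaneously. Take $R=\rho/r$ and $\xi=R\xi_0$. ∎

## 3. Proof of Theorem B

We first turn Proposition 3 into a uniform $L^2$ estimate, in the spirit of Beurling's method of weak limits. The next lemma ensures that the limit is nonzero.

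**Lemma 4.** *Let $u_k,e_k\in L^2(\mathbb R^n)$ satisfy $\|u_k\|_2=1$ and $\|e_k\|_2<\delta_k\to0$. Then there are $z_k\in\mathbb R^{2n}$ and $c_k>0$ such that, along a subsequence,*
$$c_k\pi(z_k)^*u_k\to u\ne0,\qquad c_k\pi(z_k)^*e_k\to0\qquad\text{in }\mathcal S'.$$

*Proof.* Let $(\varphi_\alpha)_{\alpha\in\mathbb N_0^n}$ be the Hermite basis. Let $\mathcal H_s$ be the Hilbert space of tempered distributions with finite norm
$$\|v\|_{(s)}^2=\sum_\alpha(1+|\alpha|)^{-s}|\langle v,\varphi_\alpha\rangle|^2.$$
The inclusion $\mathcal H_{n+1}\subset\mathcal H_{n+2}$ is compact, and the inclusion $\mathcal H_{n+2}\subset\mathcal S'$ is continuous.

For $s>n$ and $v\in L^2$, Moyal's identity gives
$$\int\|\pi(z)^*v\|_{(s)}^2\,dz=\gamma_s\|v\|_2^2,\qquad\gamma_s=\sum_\alpha(1+|\alpha|)^{-s}<\infty .$$
Put $K=2\gamma_{n+1}/\gamma_{n+2}$. There is a point $z=z_k$ at which
$$\|\pi(z)^*u_k\|_{(n+1)}^2+\delta_k^{-2}\|\pi(z)^*e_k\|_{(n+1)}^2<K\|\pi(z)^*u_k\|_{(n+2)}^2,$$
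because this strict inequality holds after integration in $z$.

Let $c_k=\|\pi(z_k)^*u_k\|_{(n+2)}^{-1}$. The vectors $c_k\pi(z_k)^*u_k$ are bounded in $\mathcal H_{n+1}$ and have norm $1$ in $\mathcal H_{n+2}$. A subsequence therefore converges in $\mathcal H_{n+2}$ to a vector of norm $1$. Finally, $\|c_k\pi(z_k)^*e_k\|_{(n+1)}^2\le K\delta_k^2\to0$. ∎

**Proposition 5.** *There is $\delta=\delta(n,\nu)\in(0,1)$ with the following property. If $(X,Y)$ is $(\nu,\delta)$-admissible, $u\in L^2$ and $\operatorname{supp}\hat u\subset Y(1)$, then*
$$\|u\|_{L^2(\mathbb R^n\setminus X(\delta))}\ge\delta\|u\|_2 .$$

*Proof.* Suppose not. Then there are $\delta_k\to0$, $(\nu,\delta_k)$-admissible pairs $(X_k,Y_k)$, and unit vectors $u_k$ with $\operatorname{supp}\hat u_k\subset Y_k(1)$, such that $e_k=u_k1_{\mathbb R^n\setminus X_k(\delta_k)}$ has norm less than $\delta_k$.

Apply Lemma 4. A time-frequency shift translates the support and the Fourier support, and admissibility is unchanged when $X_k$ and $Y_k$ are translated separately. So after translating the sets and renaming the functions, we have $u_k\to u\ne0$ and $u_k-e_k\to u$ in $\mathcal S'$, with
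$$\operatorname{supp}(u_k-e_k)\subset X_k(\delta_k),\qquad\operatorname{supp}\hat u_k\subset Y_k(1).$$

Let $S=\operatorname{supp}u$ and $\Sigma=\operatorname{supp}\hat u$. If $x\in S$, then $\operatorname{dist}(x,X_k)\to0$. Otherwise a subsequence of $u_k-e_k$, and hence $u$, would vanish on a fixed neighbourhood of $x$. In the same way, $\limsup_k\operatorname{dist}(\xi,Y_k)\le1$ for $\xi\in\Sigma$. Hence, for all $x$ and $\xi$,
$$\limsup_k\operatorname{dist}(x,X_k)\le\operatorname{dist}(x,S),\qquad\limsup_k\operatorname{dist}(\xi,Y_k)\le\operatorname{dist}(\xi,\Sigma)+1.$$
These bounds are uniform on compact sets, since distance functions are $1$-Lipschitz.

Take $W,x,r,\xi,\rho$ from Proposition 3, with $\varepsilon=\nu/4$ and $\rho\ge4/\nu$. For large $k$ we have $\delta_k\le r\le1\le\rho\le\delta_k^{-1}$, and
$$\sup_{v\in W,\ |v|\le r}\operatorname{dist}(x+v,X_k)<\nu r,\qquad\sup_{v\in W^\perp,\ |v|\le\rho}\operatorname{dist}(\xi+v,Y_k)<\nu\rho .$$
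Both alternatives in the definition of admissibility fail for $W$. This is a contradiction. ∎

We finish with the iteration over scales introduced by Bourgain and Dyatlov [BD].

*Proof of Theorem B.* Let $\delta$ be as in Proposition 5. Fix a Schwartz function $\chi\ge0$ with $\int\chi=1$ and $\operatorname{supp}\hat\chi\subset B(0,1/2)$. For $L\ge2$, put $\varepsilon=\int_{|x|>\delta L/2}\chi$. Since $\varepsilon\to0$ as $L\to\infty$, we can fix $L=L(n,\nu)$ so that $\varepsilon<1$ and
$$\theta:=\frac{\big(1-(1-\varepsilon^2)\delta^2\big)^{1/2}}{1-\varepsilon}<1 .$$

For $j\ge0$, define
$$\psi_j=1_{X(\delta L^{-j}/2)}*\big(L^{(j+1)n}\chi(L^{j+1}\,\cdot)\big).$$
Then $0\le\psi_j\le1$ and $\operatorname{supp}\hat\psi_j\subset B(0,L^{j+1}/2)$. Also $\psi_j\ge1-\varepsilon$ on $X$, and $\psi_j\le\varepsilon$ outside $X(\delta L^{-j})$.

Let $u_0\in L^2$ with $\hat u_0=0$ outside $Y$, and set $u_{j+1}=\psi_ju_j$. Since $L^j+L^{j+1}/2\le L^{j+1}$, induction gives $\operatorname{supp}\hat u_j\subset Y(L^j)$.

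Let $m\ge0$ be the least integer with $L^mh>\delta$. For $0\le j<m$, the pair $(L^jX,L^{-j}Y)$ is $(\nu,\delta)$-admissible, because
$$[\delta,1]\subset[L^jh,L^j],\qquad[1,\delta^{-1}]\subset[L^{-j},L^{-j}h^{-1}].$$
The function $u_j(L^{-j}\,\cdot)$ has Fourier support in $(L^{-j}Y)(1)$. Applying Proposition 5 and scaling back, we get
$$\|u_j\|_{L^2(\mathbb R^n\setminus X(\delta L^{-j}))}\ge\delta\|u_j\|_2 .$$
Consequently $\|u_{j+1}\|_2^2\le\big(1-(1-\varepsilon^2)\delta^2\big)\|u_j\|_2^2$.

Define $\beta>0$ by $\theta=L^{-\beta}$. Then
$$\|u_0\|_{L^2(X)}\le(1-\varepsilon)^{-m}\|u_m\|_2\le\theta^m\|u_0\|_2\le(h/\delta)^\beta\|u_0\|_2 .\qquad∎$$

## 4. The short-time Fourier transform

*Proof of Theorem C.* The argument is an instance of Schur's bound for entrywise products with a Gram matrix. The commutation relation $\pi(z)\pi(w)=e^{2\pi i\sigma(z,w)}\pi(w)\pi(z)$ gives
$$\pi(w)^*\pi(z)=e^{2\pi i\sigma(z,w)}\pi(z)\pi(w)^*.$$
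Let $c_k(z)$ be the coefficients of $\pi(z)^*g$ in a fixed orthonormal basis. Then $\sum_k|c_k(z)|^2=1$, and
$$\langle\pi(z)g,\pi(w)g\rangle=e^{2\pi i\sigma(z,w)}\langle\pi(w)^*g,\pi(z)^*g\rangle=e^{2\pi i\sigma(z,w)}\sum_k\overline{c_k(z)}\,c_k(w).$$

Put $\kappa=\|1_\Omega\mathcal F_\sigma1_\Omega\|$, and let $a\in L^2$ vanish outside a bounded subset of $\Omega$. Then
$$\Big\|\int a(z)\pi(z)g\,dz\Big\|_2^2=\sum_k\big\langle\mathcal F_\sigma(a\overline{c_k}),a\overline{c_k}\big\rangle\le\kappa\sum_k\|a\overline{c_k}\|_2^2=\kappa\|a\|_2^2 .$$
The sum and integrals may be exchanged because $a\in L^1$ and $\sum_k|c_k(z)c_k(w)|\le1$.

Since $\langle V_gf,a\rangle=\langle f,\int a(z)\pi(z)g\,dz\rangle$, duality gives $\int_\Omega|V_gf|^2\le\kappa\|f\|_2^2$. ∎

*Proof of Theorem A.* We may assume $\Omega\neq\emptyset$ and $\nu\le1/2$. Define
$$\kappa=\|1_\Omega\mathcal F_\sigma1_\Omega\|\le1,\qquad\mu=\sup_w\int_\Omega e^{-\pi|z-w|^2/2}dz .$$

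*The $L^2$ estimate.* The map $J(y,\eta)=(\eta,-y)$ is orthogonal, and $\sigma(z,w)=-z\cdot Jw$. Hence $JW^\sigma=W^\perp$ and $\mathcal F_\sigma b=\hat b\circ J$. If $\Omega$ is $(\nu,h)$-admissible, then so is the pair $(\Omega,J\Omega)$. By Theorem B,
$$\kappa=\|1_{J\Omega}\mathcal F1_\Omega\|=\|1_\Omega\mathcal F^{-1}1_{J\Omega}\|\le Ch^\beta. \tag{7}$$
Theorem C now gives (2).

*The volume estimate.* Suppose $\Omega$ is $\nu$-porous on scales $h$ to $1$. Admissible sets have this property, as the choice $W=\mathbb R^{2d}$ shows.

The ball $Y=B(0,1/8)$ is $\frac12$-porous along every nonzero subspace on scales $1$ to $\infty$. So the pair $(\Omega,Y)$ is $(\nu,h)$-admissible. The function $|\mathcal F^{-1}1_Y|$ is bounded below on the unit ball. Applying Theorem B to the translates of $\mathcal F^{-1}1_Y$ gives $\sup_w|\Omega\cap B(w,1)|\le Ch^{2\beta}$. Covering $\mathbb R^{2d}$ by unit balls and summing, we obtain
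$$\mu\le Ch^\beta. \tag{8}$$

*Interpolation.* Consider the bilinear operator
$$\mathcal T(F,G)(z)=\iint F(a)G(b)\,\langle\pi(a)\varphi,\pi(z)\pi(b)\varphi\rangle\,da\,db .$$
Its kernel has modulus $e^{-\pi|z+b-a|^2/2}$. By the inversion formula, $V_gf=\mathcal T(V_\varphi f,\overline{V_\varphi g})$. We have
$$\|\mathcal T(F,G)\|_{L^1(\Omega)}\le\mu\|F\|_1\|G\|_1,$$
$$\|\mathcal T(F,G)\|_{L^\infty(\Omega)}\le2^d\|F\|_\infty\|G\|_1,$$
$$\|\mathcal T(F,G)\|_{L^2(\Omega)}\le\kappa^{1/2}\|F\|_2\|G\|_2 .$$
The first two bounds follow from the size of the kernel. For the third, $\mathcal T(F,G)=V_gf$ with $f=V_\varphi^*F$ and $g=V_\varphi^*\overline G$. Since $\|V_\varphi^*\|=1$, Theorem C applies.

Apply the bilinear Riesz–Thorin theorem twice, giving these three bounds the respective weights
$$\frac1p-\frac1{q'},\qquad\frac1q-\frac1p,\qquad\frac2{q'} .$$
The weights sum to $1$, and they are nonnegative because $q\le\min(p,p')$. For simple functions $F,G$ this yields
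$$\|\mathcal T(F,G)\|_{L^p(\Omega)}\le2^d\,\mu^{1/p-1/q'}\kappa^{1/q'}\|F\|_p\|G\|_q. \tag{9}$$
Since $1/p+1/q\ge1$, Young's inequality shows that $\mathcal T:L^p\times L^q\to L^\infty$ is bounded. So (9) extends to all $F\in L^p$ and $G\in L^q$, by density and Fatou's lemma.

Inserting (7) and (8) into (9) proves (3). Inserting (8) and $\kappa\le1$ proves the last sentence of the theorem. ∎

## 5. Optimality

**Lemma 6.** *Suppose $W$ contains no member of the closed family $\mathcal A$. Let $\Lambda\supset W$ be a subgroup of $\mathbb R^n$ consisting of uniformly separated translates of $W$. For all sufficiently small $\nu$, the following hold along every member of $\mathcal A$:*

* *for each $h\in(0,1]$, the set $\Lambda(\nu h)$ is $\nu$-porous on scales $h$ to $1$;*
* *the set $W(\nu)$ is $\nu$-porous on scales $1$ to $\infty$.*

*Proof.* By compactness, there is $c>0$ such that every $A\in\mathcal A$ contains a unit vector $v_A$ with $\operatorname{dist}(v_A,W)\ge c$. Choose $t\in(0,1]$ such that $\operatorname{dist}(v,\Lambda)=\operatorname{dist}(v,W)$ whenever $|v|\le t$. Since $\Lambda$ is a group, for $r\le1$ we have
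$$\operatorname{dist}(x,\Lambda)+\operatorname{dist}(x+trv_A,\Lambda)\ge\operatorname{dist}(trv_A,\Lambda)\ge ctr .$$
If $\nu\le ct/4$ and $r\ge h$, one of the points $x$ and $x+trv_A$ is therefore at distance at least $\nu r$ from $\Lambda(\nu h)$. When $\Lambda=W$, the restriction $r\le1$ is not needed, and taking $h=1$ gives the second claim. ∎

*Proof of Theorem D.* (i) Take $X=W(\nu h)$ and $Y=W^\perp(\nu)$. These sets have the required porosity by Lemma 6.

On $\mathbb R^n=W\oplus W^\perp$, let $u=u_1\otimes u_2$ be a nonzero $L^2$ function with $\operatorname{supp}\hat u_1\subset B(0,\nu)$ and $\operatorname{supp}u_2\subset B(0,\nu h)$. Then $\operatorname{supp}u\subset X$ and $\operatorname{supp}\hat u\subset Y$, so the norm equals $1$.

(ii) Write $\mathbb R^{2d}$ as the product of the planes with coordinates $(x_j,\omega_j)$. By the normal form for subspaces of a symplectic space, there is a symplectic matrix $G$ such that $W=G(W_1\times\dots\times W_d)$, where each $W_j$ appears in the table below. Then $W^\sigma=G(W_1^\sigma\times\dots\times W_d^\sigma)$.

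| $W_j$ | $W_j^\sigma$ | $\Lambda_j$ | unit vector $g_j\in L^2(\mathbb R)$ |
|---|---|---|---|
| $\mathbb R^2$ | $\{0\}$ | $\mathbb R^2$ | the Gaussian $\varphi$ |
| $\{0\}\times\mathbb R$ | $\{0\}\times\mathbb R$ | $\{0\}\times\mathbb R$ | $(sh)^{-1/2}1_{[0,sh]}$ |
| $\{0\}$ | $\mathbb R^2$ | $\mathbb Z^2$ | $Z^{-1}\big((sh)^{-1}1_{[0,sh]^2}\big)$ |

Here $s=\nu/(2d\|G\|)$, and $Z:L^2(\mathbb R)\to L^2([0,1]^2)$ is the unitary Zak transform. Put
$$\Lambda=G(\Lambda_1\times\dots\times\Lambda_d),\qquad\Omega_h=\Lambda(\nu h)\cap W^\sigma(\nu).$$
For small $\nu$, Lemma 6 shows that $\Omega_h$ has both porosity properties.

Each $|V_{g_j}g_j|^2$ is a probability density.

* In the first row, it gives mass $1-e^{-\pi s^2}$ to the disc $B(0,s)$.
* In the second row, it is supported in $\{|x_j|\le sh\}$.
* In the third row, it is supported in $\mathbb Z^2+[-sh,sh]^2$. Indeed, $|Zg_j|$ is $\mathbb Z^2$-periodic, and $|Z\pi(z)g_j|$ is its translate by $z$.

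By metaplectic covariance [Gr, Ch. 9], there is a unit vector $g$ with $|V_gg(Gz)|=\prod_j|V_{g_j}g_j(z_j)|$. By the choice of $s$, the matrix $G$ maps the product of the regions just listed into $\Omega_h$. Therefore
$$\|P^g_{\Omega_h}\|\ge\int_{\Omega_h}|V_gg|^2\ge(1-e^{-\pi s^2})^d=:c .$$

It follows that the continuous seminorms
$$g\mapsto\log(1/h)^{1/2}\sup_{\|f\|_2=1}\|V_gf\|_{L^2(\Omega_h)}$$
are not uniformly bounded on the unit ball of $L^2$ as $h\to0$. By the Banach–Steinhaus theorem, they are unbounded at some fixed $g$. ∎

*Proof of Corollary E.* We first prove the decay statements. A set that is $\nu$-porous along $W$ is $\nu/2$-porous along all nearby subspaces. By compactness of the Grassmannians, each hypothesis therefore holds with a single $\nu$.

Put $\lambda=2/\nu$. If $E$ is $\nu$-porous along $W$ at a scale $r\ge\lambda t$, then $E(t)$ is $\nu/2$-porous along $W$ at that scale.

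In (i), let $X=(aK)(h)$ and $Y=(bK')(1)$. For small $h$, the pair $(\lambda X,\lambda^{-1}Y)$ is $(\nu/2,\lambda^2h)$-admissible. This rescaling does not change the operator norm, so Theorem B applies. In (ii), the set $(bK)(h)$ is $(\nu/2,\lambda h)$-admissible for small $h$, so Theorem A applies.

For the converse statements, suppose $K$ is not porous along $W$. For every $\varepsilon>0$, some disc parallel to $W$, of some radius $r\le1$, lies in $K(\varepsilon r)$. Given $t>0$, put $a=t/(2\varepsilon r)$. Then $(aK)(t)$ contains the $t/2$-neighbourhood of a disc of radius $t/(2\varepsilon)$ parallel to $W$. As $\varepsilon\to0$, we have $a\to\infty$, and suitable translates of $(aK)(t)$ contain any prescribed bounded part of $W(t/2)$.

The norms in question are invariant under translation of the sets. In (i), apply the observation above to $(K,W)$ with $t=h$ and to $(K',W^\perp)$ with $t=1$. Test on a function supported in $W(h/2)$ with Fourier support in $W^\perp(1/2)$, as in Theorem D(i). This gives $N(h)=1$.

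In (ii), $W$ is a line. The second row of the table, after a rotation, provides a unit vector $g$ with $V_gg$ supported in $W(h/2)$. This gives $M(h)=1$. ∎
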